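# Intrinsic mirrors of Calabi–Yau degenerations are SYZ mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a maximally degenerate polarized Calabi–Yau manifold, and let $\check X$ be the mirror which Keel, White and Yu construct from counts of curves on $X$. We show that the essential skeleton of $\check X$ is the space of tropical theta functions of $X$, and that the theta functions of $\check X$ are valuatively independent. We deduce that the non-archimedean Calabi–Yau potentials of $X$ and $\check X$ are Legendre transforms of each other. Away from closed sets of measure zero, the two skeleta are dual Monge–Ampère manifolds.

## Introduction

### 0.1. The main theorems

Let $\mathcal O$ be the local ring of a smooth complex curve at a point, with uniformizer $t$ and fraction field $K$. We fix a smooth, geometrically connected projective variety $X$ over $K$ of dimension $n\ge2$ with trivial canonical bundle, and an ample line bundle $L$. We assume that $X$ is *maximally degenerate*: its essential skeleton $B$ has dimension $n$. After a base change, and replacing $L$ by a multiple, there is a semistable model $\mathcal X$ with simplicial dual complex on which $L$ extends to an ample line bundle $\mathcal L$. We fix one.

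Gross, Hacking and Keel [GHK15] built the mirror of a log Calabi–Yau surface from an algebra of theta functions whose structure constants count rational curves. Their construction was extended to all dimensions, and to compact degenerations, by Gross and Siebert [GS26] and by Keel, White and Yu [KWY]. We use the second version. It gives a graded algebra and a polarized variety
$$\check R=\bigoplus_{P\in CB(\mathbb Z)}\mathbb C((q))\cdot\vartheta_P,\qquad(\check X,\check L)=(\operatorname{Proj}\check R,\mathcal O(1)),$$
where $CB$ is the cone over $B$.

By definition, the skeleton of $X$ indexes sections on $\check X$. If the construction deserves its name, the skeleton $\check B$ of $\check X$ should in turn index sections on $X$, as conjectured for affine varieties in [GHK15, §0.4]. Moreover $B$ and $\check B$ should be the bases of dual torus fibrations [SYZ96]. Neither statement is visible in the definition, which gives no description of $\check B$.

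A basis of sections is *valuatively independent* if, at every point of the skeleton, the valuation of a linear combination is the least valuation of its terms. Blum and Liu [BL26] proved that each $H^0(X,mL)$ has such a basis $\{s_b\}$. We scale it so that $\min_{x\in B}\operatorname{val}_x(s_b)=0$.

**Theorem 0.1.**

1. *$\check X$ has canonical singularities and trivial canonical sheaf. Its essential skeleton $\check B$ is compact of dimension $n$, with lattice volume $L^n/n!$.*
2. *The theta functions $\vartheta_P$ are valuatively independent on $\check B$.*
3. *There are a continuous pairing $\langle\ ,\ \rangle:B\times\check B\to\mathbb R$ and, for each $m\ge1$, distinct points $y_b\in\check B(\frac1m\mathbb Z)$ such that*
$$\operatorname{val}_y(\vartheta_P)=d\,\langle P/d,y\rangle\quad(d=\deg P>0),\qquad\operatorname{val}_x(s_b)=m\,\langle x,y_b\rangle.$$
*Every rational point of $\check B$ is a point $y_b$ for some $m$. The proportion of $\check B(\frac1m\mathbb Z)$ occupied by the $y_b$ tends to $1$ as $m\to\infty$.*

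Our second main theorem concerns metrics. Let $\mu,\check\mu$ be the Lebesgue probability measures on $B,\check B$. By [BFJ15] there is a continuous semipositive potential $\varphi$ on $X^{\rm an}$, unique up to a constant, with $\operatorname{MA}(\varphi)=L^n\mu$. It is the limit of the potentials of the Ricci-flat metrics on the complex fibres $X_t$ [Li25].

**Theorem 0.2 (SYZ duality).**

1. *There is a continuous semipositive potential $\check\varphi$ on $\check X^{\rm an}$, unique up to a constant, with $\operatorname{MA}(\check\varphi)=\check L^n\check\mu$. For a suitable constant, on the skeleta,*
$$\check\varphi(y)=\max_{x\in B}\big(-\langle x,y\rangle-\varphi(x)\big),\qquad\varphi(x)=\max_{y\in\check B}\big(-\langle x,y\rangle-\check\varphi(y)\big).$$
2. *There are open sets of full measure $B_0\subset B$ and $\check B_0\subset\check B$ on which $\varphi$ and $\check\varphi$ are smooth solutions of the real Monge–Ampère equation, and a diffeomorphism $\ell:B_0\to\check B_0$. In suitable integral affine charts $\ell=d\varphi$, and $\check\varphi$ is the classical Legendre transform of $\varphi$ up to an affine function. Thus $\ell$ is an isometry of Hessian metrics, and the integral affine structure of $\check B_0$ is dual to that of $B_0$.*

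Kontsevich and Soibelman [KS01, §3] conjectured that mirror families collapse to dual Monge–Ampère manifolds; see also [GW00]. Li [Li26], using [BL26], proved that $X_t$ carries a special Lagrangian torus fibration on a set of almost full volume, governed by $(B_0,\varphi)$. Theorem 0.2 supplies the other half of the SYZ picture on the generic region: dualizing this base gives the base of the mirror. In particular it identifies Li's auxiliary space of tropical functions with the skeleton of the mirror, as hoped for in [Li25, §6.3] and [Li26, §1].

Theorem 0.1(2) gives, for compact degenerations, the valuative independence expected in [KWY, Conjecture 13.6]. Valuative independence and reciprocity were known for Looijenga pairs [M16], cluster varieties [CMMM25] and certain Laurent phenomenon algebras [F26]. All of these have torus charts, which $X$ does not. For toric degenerations a discrete Legendre duality is built into the construction [GS06], and for certain hypersurfaces the potential was found by optimal transport between dual polytopes [HJMM24].

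### 0.2. The heuristic

For a degenerating abelian variety, $B$ and $\check B$ are flat tori. Up to functions of one variable, the valuation of a theta function is half the squared distance from the point indexing it. Reciprocity is the symmetry of distance, and the optimal transport map is the Legendre transform.

A squared distance function has a connected domain of smoothness, the complement of the cut locus. We show that $\operatorname{val}(s_b)$ always has the analogous property. On the mirror, this connectedness says that a certain degeneration is irreducible, and so defines a valuation.

### 0.3. Outline of the proof

We use one property of $\check R$. Each polarized snc model of $X$ degenerates $\check R$ to a Stanley–Reisner ring, the analogue of the vertex of [GHK15]. This is recalled in §1. In §2 we compare two models to find the local equation of the mirror along its double locus.

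In §3 we combine this equation with Kollár's connectedness theorem to attach a point $y_b\in\check B$ to each $s_b$. In §4 we show that the closure of these points has non-zero cohomology in degree $n$. Since $\check B$ is a pseudomanifold, the closure is all of $\check B$. We compare lattices in §5 and prove Theorem 0.2 in §6.

The multigraded Rees family of §4 is borrowed from [BL26]. The use of Okounkov bodies and Kantorovich duality follows [Li25, Li26].

### 0.4. Further directions

Our proofs will apply to the algebra of [GS26] once it is known to be independent of the model. We do not address convergence in $q$, or the behaviour of the metrics near the excluded null sets. Nor do we prove that $X$ is a fibre of its double mirror family; Theorem 0.1 is the tropical form of that statement.

## 1. Basics

### 1.1. Models and skeleta

A *model* is a normal, flat, projective $\mathcal O$-scheme with generic fibre $X$. Scale the volume form $\Omega$ so that $\eta=\Omega\wedge dt/t$ has at most simple poles along the components of $\mathcal X_0$, and has at least one pole. A component of the central fibre of an snc model $\mathcal Y$ is *essential* if $\eta$ has a pole along it. A stratum is essential if all components containing it are.

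The essential strata define a cone complex $\Sigma_{\mathcal Y}$. Its support $CB$ is a set of monomial valuations independent of $\mathcal Y$. We put $\deg P=P(t)$, so that $B=\{\deg=1\}$, and $CB(\mathbb Z)$ is the set of integer-valued points. The space $B$ is a connected closed pseudomanifold and a rational homology manifold [NX16, KX16], oriented by the residues of $\eta$.

Let $R_m=H^0(X,mL)$. For $0\neq s\in R_m$, put $f_s(P)=P(s)$, computed with a local generator of $m\mathcal L$. This function is integral, piecewise linear and concave on each cone of $\Sigma_{\mathcal X}$. The functions $f_s/m$ are uniformly Lipschitz on $B$ [Li25, Lemma 2.3].

A *polarized model* $(\mathcal Y,\mathcal M)$ is an snc model, with possibly non-reduced central fibre, and an ample $\mathbb Q$-line bundle extending $L$. We require the cones of $\Sigma_{\mathcal Y}$ to be determined by their rays. Writing $\mathcal M=\mathcal L-F$ on a common model, with $F$ vertical, we set $f_{\mathcal M}(P)=P(F)$.

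**Theorem 1.1** (Blum–Liu [BL26]). *For every $m\ge1$, $R_m$ has a basis $\{s_b\}$ such that $f_{\sum c_bs_b}=\min_b(\operatorname{ord}_tc_b+f_{s_b})$ on $B$ for all $c_b\in K$.*

A basis over the completion of $K$ can be approximated by one over $K$, so the choice of field is immaterial. We write $f_b=f_{s_b}$, normalized by $\min_Bf_b=0$. Call $x\in B$ *generic* if it is interior to a maximal simplex and lies on no rational hyperplane. Every $f_s$ is affine near such a point.

**Lemma 1.2.** *Let $x$ be generic. Distinct basis elements of $R_m$ have distinct differentials $d_xf_b$. If $s\in R_m$ and $d_xf_s=d_xf_b$, then $f_s-f_s(x)\le f_b-f_b(x)$ on $B$.*

*Proof.* Two functions $f_b,f_{b'}$ with the same differential differ near $x$ by an integer. The residue field of $x$ is $\mathbb C$, so a combination of $s_b$ and $s_{b'}$ would cancel their leading terms, contradicting Theorem 1.1. For the second claim, the term dominating at $x$ in the expansion of $s$ must be a multiple of $s_b$. Now apply Theorem 1.1. ∎

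### 1.2. Mirror algebras

Let $\check R$ be a commutative graded $\mathbb C((q))$-algebra with basis $\vartheta_P$, $P\in CB(\mathbb Z)$, and write $\vartheta_{P_1}\vartheta_{P_2}=\sum_Q\alpha(P_1,P_2;Q)\vartheta_Q$. For a homogeneous function $f$ on $CB$ put
$$\delta_f(P_1,P_2;Q)=\operatorname{ord}_q\alpha(P_1,P_2;Q)+f(Q)-f(P_1)-f(P_2).$$
If $\delta_f\ge0$ and $f(CB(\mathbb Z))\subset\frac1e\mathbb Z$, then
$$A_f=\bigoplus_P\mathbb C[[q^{1/e}]]\cdot q^{-f(P)}\vartheta_P$$
is an algebra. Let $\bar A_f$ be its reduction modulo $q^{1/e}$. The Stanley–Reisner ring $\mathbb C[\Sigma]$ has product $\vartheta_{P_1}\vartheta_{P_2}=\vartheta_{P_1+P_2}$ if $P_1,P_2$ lie in a common cone of $\Sigma$, and $0$ otherwise.

**Definition 1.3.** $\check R$ is a *mirror algebra* for $(X,L)$ if, for every polarized model, $\delta_{f_{\mathcal M}}\ge0$ and $\bar A_{f_{\mathcal M}}=\mathbb C[\Sigma_{\mathcal Y}]$ as algebras with basis.

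We prove both main theorems for every mirror algebra. To see that one exists, we quote the following.

**Theorem 1.4** (Keel–White–Yu [KWY]). *For each snc model $\mathcal Y$, counts of analytic disks define numbers $\chi(P_1,P_2,Q,\beta)\in\mathbb Q$, for effective curve classes $\beta$ in $\mathcal Y_0$, with these properties.*

1. *They are the structure constants of a commutative associative algebra over the completed monoid ring of curve classes.*
2. *The terms with $\beta=0$ define $\mathbb C[\Sigma_{\mathcal Y}]$.*
3. *If $\chi\neq0$, then $F\cdot\beta=P_1(F)+P_2(F)-Q(F)$ for all vertical divisors $F$.*
4. *For a morphism of snc models, the numbers on the target are obtained from those on the source by pushing forward curve classes.*

Put $\alpha=\sum_\beta\chi\,q^{\mathcal L\cdot\beta}$ on $\mathcal X$. By (3) and (4), applied on a common model, the structure constants in the basis $q^{-f_{\mathcal M}(P)}\vartheta_P$ are $\sum_\beta\chi\,q^{\mathcal M\cdot\beta}$ on $\mathcal Y$. As $\mathcal M$ is ample, (2) shows that we have a mirror algebra. This is the algebra of the introduction. Sections of powers of $\check L$ are measured on the model $\check{\mathcal X}=\operatorname{Proj}A_{f_{\mathcal L}}$.

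The convexity inequality of [KWY] follows formally from the definition.

**Lemma 1.5.** *For $0\ne s\in R_m$, the function $f_s/m$ is a uniform limit on $B$ of functions $f_{\mathcal M}$. In particular $\delta_{f_s/m}\ge0$.*

*Proof.* Embed $X$ by $s^k$ together with $t^N$ times a basis of $R_{km}$, and normalize the closure. For $N\gg0$ the function attached to $\frac1{km}\mathcal O(1)$ is $f_s/m$. Resolve, and subtract a small exceptional divisor to regain ampleness. ∎

### 1.3. Finite generation

Let $V$ be the set of primitive ray generators of $\Sigma_{\mathcal Y}$ for a polarized model, and let $\mathbf d=(\deg P)_{P\in V}$. With variables $u_P$, define
$$\mathcal R=\bigoplus_{m\ge0,\ a\in\mathbb Z^V}\{s\in R_m: f_s|_V\ge a\}\,u^{-a}.$$
Its part with $m=0$ is the regular ring
$$\mathcal R_0=\mathcal O[u_P,\tau^{\pm1}]/(t-\tau u^{\mathbf d}).$$
By Theorem 1.1, $\mathcal R$ is free over $\mathcal R_0$ on $1$ and the elements $s_bu^{-f_b|_V}$. For $a\in\mathbb Q^V$ put $R(a)=\bigoplus_m\{s\in R_m:f_s|_V\ge ma\}$.

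**Lemma 1.6.** *The rings $\mathcal R$ and $R(a)$ are finitely generated over $\mathcal O$. The scheme $\operatorname{Proj}R(a)$ is a model whose vertical components belong to $V$. It is constant on the open chambers of a locally finite polyhedral decomposition of $\mathbb R^V$.*

*Proof.* The minimal model program contracts exactly the inessential components of $\mathcal Y_0$. It gives a $\mathbb Q$-factorial model $\mathcal Y'$ with $K_{\mathcal Y'}+\mathcal Y'_{0,\rm red}\sim0$ [NX16]. Subtracting a small multiple of $\operatorname{div}t$ from the boundary makes this pair klt.

The graded pieces of $\mathcal R$ are spaces of sections of divisors on $\mathcal Y'$, which are big when $m>0$. By the Lipschitz bound, the basis elements have degrees in a cone $|a_P|\le Cm$. The claims now follow from [BCHM10, Corollaries 1.1.5 and 1.1.9]. ∎

## 2. The mirror along its double locus

Fix a polarized model $(\mathcal Y,\mathcal M)$ and a codimension one cone $\rho=\langle v_1,\dots,v_n\rangle$ of $\Sigma_{\mathcal Y}$, with curve $C=Y_1\cap\dots\cap Y_n$. We call $\rho$ *good* if $C\cong\mathbb P^1$ meets exactly two further components $Y_\pm$, both essential.

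In that case let $z_\pm=C\cap Y_\pm$, with cones $\sigma_\pm=\langle\rho,v_\pm\rangle$. We place both cones in a lattice $\Lambda$ by imposing
$$v_++v_-=-\sum_i(Y_i\cdot C)v_i.$$
If $P_\pm\in v_\pm+\rho$ and $Q=P_++P_-\in\rho$, then for every vertical divisor $F$,
$$P_+(F)+P_-(F)-Q(F)=F\cdot C.\tag{2.1}$$

**Proposition 2.1.** *Let $\rho$ be good, and put $\kappa=\mathcal M\cdot C$ and $\delta=\delta_{f_{\mathcal M}}$. There are integral points $P_\pm\in v_\pm+\rho$, with $Q=P_++P_-\in\rho$, such that $\delta(P_+,P_-;Q')\ge\kappa$ for all $Q'$, with equality for $Q'=Q$.*

*Proof.* In this proof $f_s$ is measured against $\mathcal M$. Lemma 1.5 then reads
$$m\,\delta(P_+,P_-;Q')\ge f_s(P_+)+f_s(P_-)-f_s(Q').\tag{2.2}$$

Take $m$ large and divisible. Choose a section $s_0$ of $m\mathcal M$, and sections $s_j$ of $m\mathcal M-Y_j$ for $j=+,1,\dots,n$, whose restrictions to $C$ vanish only at $z_-$. Let $H_j$ be their horizontal divisors and $k_j=H_j\cdot C$, so that $k_0=m\kappa$.

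Choose $P_\pm$ so that all coordinates of $P_\pm-v_\pm$ are very large and $Q$ is primitive. This is possible as $n\ge2$. Then $P_+,P_-$ are part of a basis of $\Lambda$.

Modulo the ideal of $C$, the equation of $H_j$ at $z_-$ is a unit times the $k_j$-th power of the equation of $Y_-$. Hence its valuation is linear on $\langle Q,P_-\rangle$, with values $0$ at $Q$ and $k_j$ at $P_-$.

*Step I. The inequality.* Suppose $\delta(P_+,P_-;Q')<\kappa$. Applying (2.2) to a general section of $m\mathcal M-Y_i$ gives $Q'(Y_i)>0$ for $i=1,\dots,n$. So $Q'\in\sigma_+\cup\sigma_-$. If $Q'\in\sigma_+$, then (2.2) for $s_0$ gives $\delta\ge\kappa$, a contradiction. The case $Q'\in\sigma_-$ is symmetric.

*Step II. A ruled divisor.* Put $w_j=s_j/s_0$. These are local equations of the $Y_j$ along $C\setminus\{z_-\}$, and $w_+$ restricts to a coordinate on $C$. Since $k_j-k_0=-Y_j\cdot C$, their valuations on $\langle P_+,Q\rangle\cup\langle Q,P_-\rangle$ are the restrictions of a basis of $\Lambda^*$.

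We may therefore choose a basis $a,b,g_1,\dots,g_{n-1}$ of the monomials in the $w_j$, with $a/b=w_+$, whose values on $(P_+,P_-)$ are $(1,0)$, $(0,1)$ and $(0,0)$ respectively.

Let $U\to\mathcal Y$ be the partial toroidal modification given by these two cones. It is smooth, with vertical divisors $E_+,E,E_-$ corresponding to $P_+,Q,P_-$. The divisor $E$ is a $\mathbb G_m^{n-1}$-torsor over $C$.

The strict transform of $H_j$ can meet $E$ only in the fibre over $z_-$. By linearity it does not contain this fibre, so it is disjoint from $E$. Remove these strict transforms from $U$. Then
$$\operatorname{div}a=E_++E,\qquad\operatorname{div}b=E_-+E,$$
and the $g_i$ are units identifying $E$ with $\mathbb P^1\times\mathbb G_m^{n-1}$.

Let $\Gamma$ be the generic $\mathbb P^1$, defined over $\mathbb C(g)$. Its conormal bundle is $\mathcal O(1)$, with sections $a,b$. So the ring of formal functions along $\Gamma$ is $\mathbb C(g)[[a,b]]$.

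*Step III. Contracting the ruling.* Put $s=\prod_js_j$, including $s_0$. For $k\gg0$ and then $N\gg0$, embed $X$ by the sections
$$s^k,\quad s^ka,\quad s^kb,\quad s^kg_i^{\pm1},$$
together with $t^N$ times a basis of all sections of that degree. Let $\mathcal W$ be the normalized closure.

Then $U$ maps to the affine chart $s^k\ne0$ of $\mathcal W$, contracting $\Gamma$ to a point $\xi$ with residue field $\mathbb C(g)$. The ring $\widehat{\mathcal O}_{\mathcal W,\xi}$ is a normal domain of dimension two which surjects onto $\mathbb C(g)[[a,b]]$. The surjection is therefore an isomorphism. So $\mathcal W$ is snc at $\xi$, with branches $P_+$ and $P_-$, and their sum in the cone of $\xi$ is $\operatorname{ord}_E=Q$.

Resolve $\mathcal W$ away from $\xi$, and subdivide all other cones barycentrically. This gives a polarized model $(\mathcal W',\mathcal M')$ containing $\xi$. By Definition 1.3, $\delta_{f_{\mathcal M'}}(P_+,P_-;Q)=0$.

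The horizontal divisor of $s$ misses $\xi$, so on $\mathcal W'$ the inequality of Lemma 1.5 for $s$ and $(P_+,P_-;Q)$ is an equality. That inequality does not depend on the model. On $\mathcal Y$ we have
$$f_s(P_+)+f_s(P_-)-f_s(Q)=\kappa\deg s.$$
Hence $\delta(P_+,P_-;Q)=\kappa$. ∎

Now let $A$ be a graded algebra, free over $\mathbb C[[\epsilon]]$, with $A/\epsilon A=\mathbb C[\Sigma_{\mathcal Y}]$. It is finitely generated by Nakayama's lemma. For a cone $\sigma$, let $\mathfrak p_\sigma$ be the prime generated by $\epsilon$ and the $\vartheta_P$ with $P\notin\sigma$.

**Lemma 2.2.** *Suppose $\vartheta_{P_+}\vartheta_{P_-}=\epsilon^kw$ in $A$, with $P_\pm\in v_\pm+\rho$, $k>0$ and $w\notin\mathfrak p_\rho$. Then $A_{\mathfrak p_\rho}$ is a normal domain.*

*Proof.* This local ring has dimension two. Its maximal ideal is generated by $\epsilon$, $x=\vartheta_{P_+}/w$ and $y=\vartheta_{P_-}$. With $k_\rho$ its residue field, its completion is a quotient of the two-dimensional normal domain $k_\rho[[x,y,\epsilon]]/(xy-\epsilon^k)$, and so equals it. ∎

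## 3. From sections to valuations

### 3.1. Connectedness

**Proposition 3.1.** *Let $s=s_b\in R_m$ be a basis element. There is a polarized model $(\mathcal Y,\mathcal M)$ such that:*

1. *every codimension one cone is good;*
2. *the closure $H$ of $\operatorname{div}s$ contains no essential stratum;*
3. *any two essential zero-dimensional strata are joined by a chain of essential one-dimensional strata disjoint from $H$.*

*Proof. Step I. A dlt model on which $H$ is nef.* Blow up strata of $\mathcal X$ to obtain a polarized model $(\mathcal X_1,\mathcal L_1)$ with $f_s$ linear on all cones. Let $V$ be its set of ray generators, and put
$$a=\big((1-\lambda)f_s/m+\lambda f_{\mathcal L_1}\big)|_V.$$
Perturb $\mathcal L_1$ by vertical divisors and take $\lambda>0$ small. Then $a$ lies in an open chamber of Lemma 1.6 whose closure contains $f_s|_V/m$. Let $\mathcal Y_1=\operatorname{Proj}R(a)$, with reduced central fibre $D$.

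Let $z$ be an essential zero-dimensional stratum of $\mathcal X_1$. In sufficiently divisible degrees, the elements of $R(a)$, divided by a power of $s$, are regular sections of a multiple of $\mathcal L_1$ near $z$. They include all global sections of that multiple. So $\mathcal X_1\dashrightarrow\mathcal Y_1$ is an isomorphism near $z$.

The components of $D$ belong to $V$, so $\operatorname{div}\eta=-D$ and $(\mathcal Y_1,D)$ is log canonical. Each of its lc centres passes through some such $z$, so the pair is dlt. Since the chamber is open, the components of $D$ are $\mathbb Q$-Cartier. The divisor $H$ is nef and big on $\mathcal Y_1$, hence semiample by the basepoint-free theorem.

*Step II. Smoothness along one-dimensional strata.* We recall the argument of [NXY19, Theorem 4.5]. Take a point of such a stratum $C$ which is not an lc centre. Pass to a local Galois cover, étale over the smooth locus and with one point above the given one, on which the $n$ components through $C$ are Cartier.

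The cover is Cohen–Macaulay, so their intersection $\tilde C$ is reduced. It is smooth, being a minimal lc centre there. Hence the cover is snc. The residue of $\eta$ is an invariant generator of $\omega_{\tilde C}$, so the group acts trivially on $\tilde C$. It acts freely at a general point of $\tilde C$, so it is trivial.

By adjunction, $C\cong\mathbb P^1$ contains exactly two zero-dimensional strata. A resolution $\mathcal Y\to\mathcal Y_1$ which is an isomorphism over the snc locus now satisfies (1) and (2).

*Step III. Connectedness.* Let $g:\mathcal Y_1\to\bar{\mathcal Y}$ be the contraction defined by $H$, so that $H=g^*\bar H$ with $\bar H$ ample. Suppose two zero-dimensional strata $z,z'$ have different images. Note that $\bar H$ misses both images.

Let $G$ be a general member of $|N\bar H|$ through the two images, for $N\gg0$. For $0<\epsilon\ll\gamma<1/N$, the pair
$$\big(\bar{\mathcal Y},\ g_*D-\epsilon\operatorname{div}t+\gamma G\big)$$
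fails to be klt at exactly these two points. The difference between $\bar H$ and its log canonical divisor is ample. Nadel vanishing, for the $\mathbb Q$-Cartier Weil divisor $\bar H$, gives a section of $\mathcal O(\bar H)$ vanishing at $g(z')$ but not at $g(z)$.

This is a section $s'\in R_m$ with $f_{s'}=f_s$ on the cone of $z$, and $f_{s'}>f_s$ inside the cone of $z'$. That contradicts Lemma 1.2.

So all zero-dimensional strata lie in one fibre of $g$. By [K13, Theorem 4.40], the minimal lc centres over a point are $\mathbb P^1$-linked. Here this means that they are joined by one-dimensional strata inside that fibre. These are disjoint from $H$. ∎

### 3.2. The skeleton of the mirror

We apply results of birational geometry over $\mathbb C[[q]]$ in the usual way, by approximating a model and a log resolution by a family over a curve; see [NX16, §4.2].

**Proposition 3.2.** *$\check X$ is normal and geometrically connected. If $\delta_f\geq0$ and $\bar A_f=\mathbb C[\Sigma_{\mathcal Y}]$ for a polarized model, then $\operatorname{Proj}A_f$ has trivial canonical sheaf and forms a log canonical pair with its central fibre.*

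*Proof.* The central fibre is a reduced connected union of toric varieties, glued along a subdivision of $B$. As $B$ is a rational homology manifold, it is Cohen–Macaulay [A02, §2.3]. The invariant volume forms of the components, signed by the orientation of $B$, glue to a generator of its dualizing sheaf. So it is Gorenstein and semi-log canonical. Hence $\check X$ is Gorenstein, reduced and geometrically connected.

Take a model as in Proposition 3.1 and $f=f_{\mathcal M}$. If $\check X$ were singular along a divisor, the closure of this divisor would contain a component of the double locus of the central fibre. Proposition 2.1 and Lemma 2.2 exclude this. So $\check X$ is normal, and log canonicity follows from inversion of adjunction.

The canonical class of $\check X$ is numerically trivial, hence torsion [G13]. A trivializing section of a power, scaled to be non-zero on the central fibre, vanishes nowhere on the model. The resulting étale cyclic cover splits over the central fibre, and so splits. ∎

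The essential skeleton $\check B$ is the set of lc places $y$ of $(\check{\mathcal X},\check{\mathcal X}_0)$ with $y(q)=1$. It may be computed on any model as in Proposition 3.2, by restricting valuations from $\mathbb C((q^{1/e}))$; see [BL26, §2]. It is a finite union of polyhedra, possibly unbounded at this stage. It is closed in the space of valuations, since log discrepancy is lower semicontinuous [JM12].

### 3.3. The valuation attached to a basis element

For a homogeneous function $f$ on $CB$ define
$$v_f\Big(\sum c_P\vartheta_P\Big)=\min_P\big(\operatorname{ord}_qc_P+f(P)\big).\tag{3.1}$$

**Theorem 3.3.** *Let $f=f_b/m$ for a basis element $s_b\in R_m$. Then $v_f$ is a valuation of $\check R$, and the valuation $y_b$ which it induces on the function field of $\check X$ lies in $\check B$.*

*Proof.* By Lemma 1.5 the algebra $A_f$ is defined. The first claim says that $\bar A_f$ is a domain.

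Take $(\mathcal Y,\mathcal M)$ as in Proposition 3.1. The function $h=f_{\mathcal M}-f$ is linear on the cones of $\Sigma_{\mathcal Y}$. Choose $e$ with $eh$ integral, and put
$$A=\bigoplus_P\mathbb C[[\epsilon]]\cdot\epsilon^{-eh(P)}\vartheta_P\ \subset\ \bar A_f\otimes\mathbb C((\epsilon)).$$
A term survives in a product in $\bar A_f$ exactly when $\delta_f=0$. In $A$ it then carries the factor $\epsilon^{e\delta_{f_{\mathcal M}}}$. Since $h$ is linear on cones, every term with $\delta_{f_{\mathcal M}}=0$ survives. So $A$ is an algebra with $A/\epsilon A=\mathbb C[\Sigma_{\mathcal Y}]$.

Let $\rho$ be a cone whose curve $C$ is disjoint from $H$, and take $P_\pm,Q$ from Proposition 2.1. By (2.1),
$$\delta_f(P_+,P_-;Q)=\tfrac1mH\cdot C=0.$$
So this term survives, and Lemma 2.2 shows that $A_{\mathfrak p_\rho}$ is a domain. Thus $\mathfrak p_{\sigma_+}$ and $\mathfrak p_{\sigma_-}$ contain the same unique minimal prime of $A$.

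By Proposition 3.1(3), a single minimal prime $\mathfrak p$ lies in $\bigcap_\sigma\mathfrak p_\sigma=\epsilon A$, where $\sigma$ runs over the maximal cones. As $\epsilon\notin\mathfrak p$, we get $\mathfrak p=\epsilon\mathfrak p=0$. Hence $A$ and $\bar A_f$ are domains.

For the second claim put $f_\lambda=f+\lambda h$, with $\lambda>0$ small and rational. Then $\bar A_{f_\lambda}=\mathbb C[\Sigma_{\mathcal Y}]$ is reduced. So $v_{f_\lambda}$ is the minimum of the valuations $v_\sigma$ along its components, and these lie in $\check B$ by Proposition 3.2.

Given non-zero homogeneous elements $r_1,\dots,r_k\in\check R$, choose $\sigma$ attaining the minimum for their product. Then
$$v_\sigma(r_i)\ge v_{f_\lambda}(r_i),\qquad\sum_iv_\sigma(r_i)=v_{f_\lambda}\Big(\prod_ir_i\Big).$$
As $v_f$ is multiplicative, $v_\sigma(r_i)\to v_f(r_i)$ for each $i$ when $\lambda\to0$. So $y_b$ lies in the closure of $\check B$, which is $\check B$. ∎

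**Corollary 3.4.** *For $N\ge1$, the expansion of $s_b^N$ contains, with unit coefficient, a basis element $s_{b'}$ with $f_{b'}=Nf_b$.*

*Proof.* By Theorems 1.1 and 3.3, $v_f$ is the minimum of valuations $v_j$ attached to the terms of the expansion. If for each $j$ there were an $r_j$ with $v_j(r_j)>v_f(r_j)$, the product of the $r_j$ would contradict this. So some $v_j$ equals $v_f$. Its coefficient is a unit by our normalization. ∎

## 4. The skeleton is exhausted

Let $T\subset C^0(B)$ be the closure of the set of functions $f_b/m$. It is compact by the Lipschitz bound. Passing to limits in Theorem 3.3, each $f\in T$ defines a valuation $v_f$ and a point $y_f\in\check B$, depending continuously on $f$.

The theta functions of the vertices generate $\mathcal O(1)$ on $\check{\mathcal X}$. By concavity, the least value of $f$ at a vertex is $0$. Hence
$$\operatorname{val}_{y_f}(\vartheta_P)=f(P).\tag{4.1}$$
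So we may regard $T$ as a compact subset of $\check B$.

**Proposition 4.1.** *$H^n(T,\mathbb C)\ne0$.*

*Proof. Step I. Finitely many coordinates.* The points of $\check B$ are monomial valuations on one projective snc model, so finitely many rational functions separate them. Each such function is a ratio of finite sums of theta functions of equal degree.

Choose a polarized model whose rays contain all the points $P$ occurring in these sums, and use the notation of §1.3. By (3.1), the restriction map
$$r:T\to\mathbb R^V/\mathbb R\mathbf d$$
is injective.

*Step II. A Gorenstein degeneration of $X$.* The scheme $\mathcal Z=\operatorname{Proj}\mathcal R$ is flat over $\operatorname{Spec}\mathcal R_0$. It is normal, since $\mathcal R$ is defined by valuations. Where all $u_P$ are non-zero, it is $X\times\mathbb G_m^V$.

The ring $\mathcal R/u_P$ embeds in a Laurent extension of the associated graded ring of the valuation $P$. So $u_P=0$ is a prime divisor $E_P$, with $\operatorname{ord}_{E_P}(gu^k)=P(g)+k_P$ for $g\in K(X)$.

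The form $\eta\wedge\bigwedge_Pdu_P/u_P$ is logarithmic on $\mathcal Y\times\mathbb A^V$. It therefore has at most a simple pole along any divisor over $\mathcal Z$. It does have a pole along each of the monomial valuations $E_P$, so its divisor on $\mathcal Z$ is $-\sum E_P$.

Thus $(\mathcal Z,\sum E_P)$ is log canonical. Since $\mathcal Z$ is smooth off the Cartier divisor $\sum E_P$, it is klt, hence Cohen–Macaulay. Its relative dualizing sheaf is generated by $\Omega$, which is invariant under $\mathbb G_m^V$.

Let $Z=\operatorname{Proj}S$ be the fibre over $u=0$, $\tau=1$. The ring $S$ is graded by $\mathbb N\times(\mathbb Z^V/\mathbb Z\mathbf d)$. The sheaf $\omega_Z$ has a non-zero section of weight zero. By Serre duality, the weight zero part of $H^n(Z,\mathcal O_Z)$ is non-zero.

*Step III. The weight zero part.* The classes of $1$ and the $s_b$ form a basis of $S$. By Step I they have distinct multidegrees. By Corollary 3.4 none is nilpotent, so $S$ is reduced.

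Choose basis elements $e_1,\dots,e_k$ of positive degree generating $S$. Let $\mathcal N$ be the simplicial complex of sets $I$ with $e_I=\prod_{i\in I}e_i\ne0$. The multidegree zero part of $S[e_I^{-1}]$ is $\mathbb C$ if $I\in\mathcal N$, and $0$ otherwise. The Čech complex of $Z$ therefore gives $H^n(\mathcal N,\mathbb C)\neq0$.

Map $|\mathcal N|$ to $\mathbb R^V/\mathbb R\mathbf d$ linearly on simplices, sending the vertex $i$ to the weight of $e_i$ divided by its degree. Rational points of $|\mathcal N|$ correspond to non-zero monomials in the $e_i$. Up to scalars these monomials are exactly the basis elements, so the image is $r(T)$.

Suppose two points with supports $I$ and $J$ have the same image. Then so do two rational points with these supports. Suitable powers of the corresponding monomials have the same multidegree, and so are proportional. As $S$ is reduced, $I\cup J\in\mathcal N$.

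Each fibre is therefore a convex subset of a single simplex. The Vietoris–Begle theorem gives $H^n(T,\mathbb C)=H^n(\mathcal N,\mathbb C)$. ∎

**Theorem 4.2.** *$T=\check B$.*

*Proof.* Take a dlt modification of $(\check{\mathcal X},\check{\mathcal X}_0)$. It has zero-dimensional strata. By [K13, Theorem 4.40], every stratum meeting the central fibre contains one, and any two are joined by one-dimensional strata in the central fibre. By adjunction, each such curve contains at most two of them.

So if $F$ is the union of the faces of $\check B$ of codimension at least two, then $\check B\setminus F$ is a dense connected $n$-manifold, possibly with boundary. By Proposition 4.1,
$$H^n_c(T\setminus F,\mathbb C)=H^n(T,\mathbb C)\ne0.$$
A proper closed subset of a connected $n$-manifold has $H^n_c=0$. Hence $T$ contains $\check B\setminus F$, and so equals $\check B$. ∎

Define $\langle x,y_f\rangle=f(x)$. This pairing is continuous. Formulas (3.1) and (4.1) give Theorem 0.1(2) and the displayed identities in (3). The points $y_b$ of degree $m$ are distinct by Lemma 1.2, and take values in $\frac1m\mathbb Z$ by (3.1).

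A rational point of $\check B$ has rational image under $r$. This image comes from a rational point of $|\mathcal N|$, so the point is some $y_b$.

Finally, an lc place of $\check X$ itself would give an unbounded ray in the compact set $\check B$. So $\check X$ is klt. Being Gorenstein, it is canonical.

## 5. The integral structures

Put $c(x,y)=-\langle x,y\rangle$. This function is convex in $x$ on each simplex of $B$. Fix a generic $x\in B$ and integral affine coordinates on its simplex. For $s_b\in R_m$ put
$$p_b=d_xc(\cdot,y_b)\in\tfrac1m\mathbb Z^n.$$
By Lemma 1.2 and Corollary 3.4, $p_b$ determines $y_b$.

The pairs $(m,mp_b)$ are all the pairs $(m,-d_xf_s)$, so they form a semigroup. It generates $\mathbb Z^{n+1}$, since $m\mathcal L-Y$ is globally generated for each component $Y$ and all $m\gg0$.

By [KK12, §1], the closure $\Delta_x$ of the $p_b$ is a convex body of volume $L^n/n!$. Moreover, for $m\gg0$, every point of $\frac1m\mathbb Z^n$ in a given compact subset of its interior occurs in degree $m$.

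**Proposition 5.1.** *The assignment $p_b\mapsto y_b$ extends to a continuous injection $y_x:\operatorname{Int}\Delta_x\to\check B$ with the following properties.*

1. *For each $p\in\operatorname{Int}\Delta_x$ there are neighbourhoods $N$ of $x$ and $N'$ of $p$ such that*
$$c(z,y_x(w))=c(x,y_x(w))+w\cdot(z-x)\qquad(z\in N,\ w\in N').$$
2. *Away from a closed null set, $y_x$ is a local isomorphism of integral affine manifolds.*
3. *$y_x$ pushes Lebesgue measure forward to the lattice volume of $\check B$.*

*Proof.* Apply Lemma 1.2 to products of basis elements. It shows that, for each $z\in B$, the function
$$w\mapsto c(z,y_x(w))-c(x,y_x(w))$$
is convex on rational points. These functions are uniformly bounded, hence locally uniformly Lipschitz. Since $\check B=T$, we obtain the continuous extension.

(1) Let $N'$ be a rational simplex around $p$. Choose $N$ so that $c(\cdot,y_x(w))$ is affine on $N$ for each vertex $w$ of $N'$. Convexity in $w$ gives one inequality, and convexity in $z$ gives the other. Injectivity of $y_x$ follows.

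(2) Choose a lattice basis $P_0,\dots,P_n$ in the cone over $N$. By (1), the coordinates of $w\in N'$ are the valuations at $y_x(w)$ of degree zero monomials in the $\vartheta_{P_i}$. So $y_x$ is a section of an integral piecewise affine map $\check B\to\mathbb R^n$.

Away from finitely many hyperplanes, $y_x$ is thus locally the inverse of an integral affine map from an open $n$-cell. It also sends $\frac1m\mathbb Z^n\cap N'$ into $\check B(\frac1m\mathbb Z)$ for $m\gg0$. So it too is integral.

(3) The measures $m^{-n}\sum_b\delta_{y_b}$ converge to the push-forward of Lebesgue measure. By (2), this is the restriction of lattice volume to an open subset of $\check B$.

On the other hand, $r$ is piecewise affine and injective, and $r(\check B)$ is covered by the images of the simplices of $\mathcal N$. For divisible $m$, the monomials in the $e_i$ fill each $n$-dimensional image with positive density. So the limit measure dominates a positive multiple of lattice volume, and the open subset has full measure. ∎

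In particular $\operatorname{vol}\check B=L^n/n!$, so $\#\check B(\frac1m\mathbb Z)\le(1+o(1))\dim R_m$. This completes the proof of Theorem 0.1.

## 6. Legendre duality

### 6.1. The potentials

For a continuous function $\phi$ on $B$ put $\phi^c(y)=\max_x(c(x,y)-\phi(x))$, and define $\psi^c$ symmetrically for $\psi$ on $\check B$. Kantorovich duality [V09, Theorem 5.10] gives continuous functions $\phi=\psi^c$ and $\psi=\phi^c$ minimizing
$$\int\phi\,d\mu+\int\psi\,d\check\mu\qquad\text{subject to }\phi(x)+\psi(y)\ge c(x,y).$$
It also gives a measure $\pi$ with marginals $\mu,\check\mu$, supported on
$$\mathcal C=\{(x,y):\phi(x)+\psi(y)=c(x,y)\}.$$

*Proof of Theorem 0.2(1).* Define potentials on $X^{\rm an}$ and $\check X^{\rm an}$ by
$$\Phi=\sup_{m,b}\big(\tfrac1m\log|s_b|-\psi(y_b)\big),\qquad\Psi=\sup_{\deg P=d>0}\big(\tfrac1d\log|\vartheta_P|-\phi(P/d)\big).$$
By Theorem 0.1 they restrict to $\phi$ and $\psi$ on the skeleta.

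We first check that they are continuous and semipositive. The function $\phi$ is a uniform limit of finite maxima of functions $-f_b/m+\text{const}$, with rational constants. Each such maximum is $-f_s/\deg s$ for a general combination $s$ of scaled powers of the $s_b$. By Lemma 1.5, $\phi$ is a uniform limit of functions $-f_{\mathcal M}$. Replacing $\phi$ by $-f_{\mathcal M}$ turns $\Psi$ into a Fubini–Study potential, because $A_{f_{\mathcal M}}$ is finitely generated.

Likewise $\psi$ is a uniform limit of finite maxima of functions $c(x,\cdot)+\text{const}$, with $x$ and the constants rational. Replacing $\psi$ by such a maximum turns $\Phi$ into the Fubini–Study potential of a finitely generated ring $R(a)$. So $\Phi$ and $\Psi$ are uniform limits of Fubini–Study potentials.

Now let $h$ be continuous on $\check X^{\rm an}$. On sections of $d\check L$, the supremum norm for $\Psi+\epsilon h$ dominates the supremum taken over $\check B$ alone. For the latter norm the $\vartheta_P$ are orthogonal, by Theorem 0.1(2), and have logarithmic norms $d\,(\psi+\epsilon h)^c(P/d)$. When $\epsilon=0$ the two norms agree, by the definition of $\Psi$.

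Recall that the relative volume $\operatorname{vol}(\Psi+\epsilon h,\Psi)$ is the limit of
$$\frac{n!}{d^{n+1}}\log\frac{\det\|\cdot\|_{d\Psi}}{\det\|\cdot\|_{d(\Psi+\epsilon h)}}.$$
The points $P/d$ equidistribute to $\mu$, so
$$\operatorname{vol}(\Psi+\epsilon h,\Psi)\le\check L^n\int\big(\psi^c-(\psi+\epsilon h)^c\big)d\mu\le\epsilon\,\check L^n\int h\,d\check\mu.$$
The second inequality is the minimality of $(\phi,\psi)$.

By [BGM22], which allows singular varieties, the left side equals $\epsilon\int h\operatorname{MA}(\Psi)+o(\epsilon)$. Taking both signs of $\epsilon$ gives $\operatorname{MA}(\Psi)=\check L^n\check\mu$.

The $y_b$ equidistribute to $\check\mu$ by §5, so the same argument gives $\operatorname{MA}(\Phi)=L^n\mu$. Continuous semipositive solutions are unique up to a constant [YZ17]. Thus, after adjusting constants, $\Phi=\varphi$, and we take $\check\varphi=\Psi$. ∎

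### 6.2. The generic region

We quote one result of Li [Li26, main theorem and §2.6], whose hypothesis is Theorem 1.1. *There is an open set $W\subset B$ of full measure, contained in the open maximal simplices, on which $\phi$ is smooth and has real Monge–Ampère measure $(L^n/n!)\mu$.*

**Lemma 6.1.** *If $x\in W$ is generic, then $p=d\phi(x)$ lies in the interior of $\Delta_x$.*

*Proof.* Measure lengths by the Hessian of $\phi$ at $x$. Let $D_\epsilon$ be the closed ball of radius $\epsilon$ about $x$, and $D_\epsilon^*$ the dual ball about $p$. Let $E_\epsilon$ be the set of $w\in\operatorname{Int}\Delta_x$ such that $(x',y_x(w))\in\mathcal C$ for some $x'\in D_\epsilon$. By Proposition 5.1(3) and the existence of $\pi$,
$$\operatorname{vol}E_\epsilon\ge\frac{L^n}{n!}\mu(D_\epsilon)=(1+o(1))\operatorname{vol}D_\epsilon^*.$$

Let $w\in E_\epsilon$ and $y=y_x(w)$. The convex function $c(\cdot,y)-\psi(y)$ lies below $\phi$ and touches it at $x'$. It therefore lies above the tangent plane of $\phi$ at $x'$. So its value at $x$ is at least $\phi(x)-(\frac12+o(1))\epsilon^2$.

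Its own tangent plane at $x$ has slope $w$ and lies below $\phi$. Evaluating at distance $\epsilon$ in the direction of $w-p$ gives $|w-p|\le(1+o(1))\epsilon$.

Hence $\Delta_x$ has density one at $p$. As $\Delta_x$ is convex, $p$ is an interior point. ∎

*Proof of Theorem 0.2(2).* Let $x\in W$ be generic. Take $N\subset W$ and an open $N'$ as in Proposition 5.1(1) for $p=d\phi(x)$, shrinking $N$ so that $d\phi(N)\subset N'$.

Let $z\in N$ be generic and $(z,y)\in\mathcal C$. Then $c(\cdot,y)$ is differentiable at $z$, with differential $d\phi(z)$. Write $y$ as a limit of points $y_b$. By convexity, the differentials $w_b=d_zc(\cdot,y_b)$ converge to $d\phi(z)$.

Once $w_b\in N'$, the basis points $y_b$ and $y_x(w_b)$ have the same differential at the generic point $z$, so they coincide. Thus $y=y_x(d\phi(z))$.

The maps $y_x\circ d\phi$ therefore glue to a continuous map $\ell$ on an open set of full measure. The measure $\pi$ is concentrated on its graph, so $\ell_*\mu=\check\mu$.

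Remove a closed null set so that Proposition 5.1(2) applies. Then $\ell$ is a local diffeomorphism, equal to $d\phi$ in integral affine charts. By the Monge–Ampère equation it locally carries $\mu$ to $\check\mu$. Together with $\ell_*\mu=\check\mu$, this forces $\ell$ to be injective, with open image of full measure.

Finally, for $z\in N$ and $w=d\phi(z)$ we have
$$\psi(y_x(w))=w\cdot(z-x)-\phi(z)+c(x,y_x(w)).$$
The last term is piecewise affine in $w$, by Proposition 5.1(1) applied at a rational point of $N$. After removing another closed null set it is locally affine. So $\psi$ is locally the Legendre transform of $\phi$, up to an affine function.

In particular $\psi$ is smooth there, with Hessian inverse to that of $\phi$. Hence it solves the real Monge–Ampère equation, and $\ell$ is an isometry. ∎
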